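\documentclass[11pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{a4wide}
\usepackage{microtype}
\usepackage{hyperref}
\allowdisplaybreaks

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\pa}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\Met}{\mathcal{M}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\gf}{\mathbf{g}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}
\newcommand{\fr}{\hfill$\blacksquare$}

\title[The Ricci flow via minimizing movements]{The Ricci flow in every dimension \\ via a minimizing movement scheme \\ for Perelman's entropy}
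\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we prove that the Ricci flow on a closed manifold of any dimension is a minimizing movement of Perelman's entropy $\lambda$ with respect to the $L^2$ distance. Each step is a minimization over a bi-Lipschitz neighborhood of the previous metric, whose size depends only on the dimension. For small time steps the minimizers exist, are unique and smooth, and converge to the flow at the optimal rate on every compact time interval before the first singularity. The main ingredient is an $L^2$ semiconcavity inequality for $\lambda$ that requires no control on the derivatives of the perturbation. We also show that the Ricci iteration with small time step exists and converges to the Ricci flow for an arbitrary Riemannian initial metric.
\vskip5pt
\noindent\textsc{Keywords}: Ricci flow; Perelman's entropy; minimizing movements; Ricci iteration.
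\vskip5pt
\noindent\textsc{AMS subject classifications:} 53E20; 58E11; 58D17; 35K59.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

De Giorgi's method of minimizing movements~\cite{DG,AGS} constructs a gradient flow from two ingredients only, an energy and a dissipation, by solving a sequence of minimum problems. It has been carried out for the mean curvature flow in~\cite{ATW,LS}, for the Fokker--Planck equation in~\cite{JKO}, and for the Calabi flow in~\cite{Str}. For surface diffusion a scheme was proposed in~\cite{CT}, and its consistency with classical solutions has been proved in~\cite{CFJK,KK}. Here we address the corresponding problem for Hamilton's Ricci flow~\cite{Ham}
\begin{equation}\label{RF}
\pa_t g=-2\Ric_g
\end{equation}
on a closed manifold $M$ of dimension $n\ge2$.

Perelman~\cite{Per} discovered that~\eqref{RF} has a gradient structure. Consider the entropy
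\begin{equation}\label{lambda}
\lambda(g):=\min\Big\{\int_M\big(R_g+|\nabla f|_g^2\big)e^{-f}\,dV_g\ :\ \int_Me^{-f}\,dV_g=1\Big\},
\end{equation}
let $f_g$ be the minimizer, and set $m_g:=e^{-f_g}dV_g$. If a variation $v$ of the metric $g$ is measured by
\begin{equation}\label{norm}
\|v\|_g^2:=\int_M|v|_g^2\,dm_g,
\end{equation}
then the gradient flow of $-2\lambda$ is formally
\begin{equation}\label{MAINEQ}
\pa_t g=-2\big(\Ric_g+\nabla_g^2f_g\big),
\end{equation}
which differs from~\eqref{RF} by a family of diffeomorphisms. To the best of our knowledge, it has remained open whether this structure generates the flow in the sense of De Giorgi, and even whether a single step of such a scheme has a minimizer.

The results we know on implicit time discretizations of~\eqref{RF} concern special geometries. In dimension two the flow reduces to a scalar equation for the conformal factor. Ma and Witt~\cite{MW} apply a variational scheme to equations of this type on a sphere with two conical points, and observe that the situation in higher dimension is unclear. On K\"ahler manifolds, where the problem is again scalar, Rubinstein~\cite{Rub} introduced the Ricci iteration, which in our normalization reads
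\begin{equation}\label{RI}
\frac{g_{k+1}-g_k}{\tau}=-2\big(\Ric_{g_{k+1}}-\kappa\, g_{k+1}\big),\qquad\kappa\in\R.
\end{equation}
Darvas and Rubinstein~\cite{DR} proved its convergence as $k\to\infty$, modulo automorphisms, on K\"ahler--Einstein Fano manifolds. In the K\"ahler setting they also state the expectation that the iteration converges to the Ricci flow as $\tau\to0$, see~\cite[Section 1.2]{DR}. For non-K\"ahler metrics, the iteration with $\kappa=2\tau=1$ has been studied on homogeneous spaces in~\cite{PR} and near certain Einstein metrics in~\cite{BH}.

The scheme studied here (see Section~\ref{sec:setting}) is
\begin{equation}\label{scheme}
g_{k+1}\in\operatorname{argmin}\Big\{-2\lambda(g)+\frac1{2\tau}\|g-g_k\|_{g_k}^2\ :\ \max_M|g-g_k|_{g_k}\le\eps\Big\}.
\end{equation}
As in the constrained schemes of~\cite{CFJK,KK}, the dissipation is computed in the geometry of the previous step, and the competitors lie in a uniform neighborhood of it. The size $\eps$ of this neighborhood does not depend on $\tau$ and can be taken to depend on $n$ only. No derivative of the competitors is constrained. Some constraint is necessary, since otherwise the infimum may be $-\infty$, see Remark~\ref{rem:constraint}.

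Our main result is Theorem~\ref{thm:main}. Let $g_0$ be any smooth metric, let $\gf(t)$ be the solution of~\eqref{MAINEQ} starting from it, and let $T$ be smaller than its maximal existence time. We prove that, for small $\tau$, every step of~\eqref{scheme} up to time $T$ has exactly one minimizer among smooth metrics, that the constraint is never active, and that
\[
\max_{k\tau\le T}\|g_k-\gf(k\tau)\|_{C^j}=O(\tau)\qquad\text{for every }j\in\N.
\]
The rate is optimal. We make no claim about the behavior of the scheme beyond the first singular time.

The main difficulty is the invariance of $\lambda$ under diffeomorphisms. Because of it, the sublevel sets of the functional in~\eqref{scheme} are not precompact even in $L^2$, and the Euler--Lagrange equation, which is nonlocal, is not elliptic. In~\cite{CFJK,KK} minimizers are controlled through an almost minimality inequality, which bounds the possible decrease of the energy by a multiple of the dissipation distance. We need a second order inequality of this kind, because it must also replace the direct method. In Theorem~\ref{thm:semi} we show that, for every smooth metric $\bar g$,
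\begin{equation}\label{semi-intro}
\lambda(\bar g+h)\le\lambda(\bar g)+D\lambda(\bar g)h+C\|h\|_{\bar g}^2\qquad\text{whenever }\max_M|h|_{\bar g}\le\eps_n.
\end{equation}
One-sided stability of scalar curvature under $C^0$ perturbations was discovered by Gromov~\cite{Gro}, and was studied with the Ricci--DeTurck flow by Bamler~\cite{Bam} and Burkhardt-Guim~\cite{BG}. We refer to~\cite{MY,Lee} for quantitative versions in terms of the $C^0$ norm, to~\cite{MY2} for convergence in measure, and to~\cite{Hama} for weighted total scalar curvature. The point of~\eqref{semi-intro} is that the first order term is exact and the remainder is quadratic in $L^2$. To prove it, we evolve $\bar g+h$ forward in time by a forced Ricci--DeTurck flow for which $\bar g$ is stationary, and we evolve a probability measure backward by the adjoint equation. The use of the conjugate heat equation is due to Perelman~\cite{Per}; for rough metrics it appears in~\cite{JSZ}. We close the estimate by bounding the Boltzmann entropy of the measure and the weighted energy of the perturbation in terms of each other.

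By~\eqref{semi-intro}, a uniformly smooth critical point of~\eqref{scheme} is its only minimizer. We construct such critical points with a discrete version of DeTurck's trick~\cite{DeT}. Changing gauge at each step is an idea used by Buttsworth and Hallgren~\cite{BH} for a fixed time step near an Einstein metric; here it is implemented along an arbitrary flow, uniformly in $\tau$. The construction applies to~\eqref{RI} as well. As a consequence we obtain, in Theorem~\ref{thm:RI}, the existence of the Ricci iteration with small time step and its convergence to the Ricci flow for every Riemannian initial metric.

Section~\ref{sec:notation} fixes the notation and Section~\ref{sec:prelim} collects three standard lemmas. The scheme is defined in Section~\ref{sec:setting}. Section~\ref{sec:semi} contains the proof of~\eqref{semi-intro}. In Section~\ref{sec:step} we solve one step of the Euler--Lagrange equation, and in Section~\ref{sec:iter} we iterate the resulting estimate. The main theorem is proved in Section~\ref{sec:main}, and Section~\ref{sec:RI} treats the Ricci iteration.

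\section{Notation and definitions}\label{sec:notation}

In the whole paper $M$ is a closed connected smooth manifold of dimension $n\ge2$, $\Met$ is the set of smooth Riemannian metrics on $M$, and $g_0\in\Met$ is the initial datum. The letter $c$ stands for positive constants depending only on $n$. The dependence of the constants $C$ is specified in each section. Both may change from one occurrence to the next.

\subsection{Riemannian geometry notation}
For $g\in\Met$ we write $\Rm_g$, $\Ric_g$, $R_g$ for its curvatures, $\nabla_g$ for its Levi-Civita connection, and $\Delta_g=\tr_g\nabla_g^2$ for the rough Laplacian. The Lie derivative is denoted by $\Lie$. Once a background metric is fixed, $A\star B$ is a linear combination, with universal coefficients, of contractions of $A\otimes B$ with respect to it.

A \emph{measure} is always a smooth positive density of total mass one. For a measure $m$ and a vector field $Z$ we define $\dv_mZ$ by $\Lie_Zm=(\dv_mZ)\,m$. If $m=e^{-f}dV_g$ and $A$ is a symmetric $2$-tensor, we set $\dv_{g,m}A:=\dv_gA-A(\nabla_gf,\cdot)$, so that
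\begin{equation}\label{ibp}
\int_M\langle A,\Lie_Zg\rangle_g\,dm=-2\int_M(\dv_{g,m}A)(Z)\,dm.
\end{equation}

\subsection{Spaces of tensor fields}
The spaces $C^j$ and $H^r$ of tensor fields are defined through $g_0$ and its connection. For $r>n/2$ the space $H^r$ is a Banach algebra, composition with a smooth fiber-preserving map is a smooth operation on it, and $H^{r+j}\subset C^j$. Given a vector field $X$, we define $\phi_X:M\to M$ by
\[
\phi_X(x):=\exp^{g_0}_x\big(X(x)\big).
\]
This is a diffeomorphism when $\|X\|_{C^1}$ is small.

\subsection{Perelman's entropy}
For $g\in\Met$ and a measure $m=e^{-f}dV_g$ we set
\[
\mathcal F(g,m):=\int_M\big(R_g+|\nabla f|_g^2\big)\,dm,\qquad S(g,m):=\Ric_g+\nabla_g^2f,
\]
and $R(g,m):=R_g+2\Delta_gf-|\nabla f|^2_g$. The contracted Bianchi identity gives
\begin{equation}\label{bianchi}
2\dv_{g,m}S(g,m)=dR(g,m).
\end{equation}
For smooth families of metrics and measures, Perelman's first variation formula (\cite[Section~1.1]{Per}, \cite[Section~5]{KL}) states that
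\begin{equation}\label{firstvar0}
\frac{d}{dt}\mathcal F(g,m)=-\int_M\langle S(g,m),\pa_tg\rangle_g\,dm+\int_MR(g,m)\,d(\pa_tm).
\end{equation}
By~\eqref{ibp} and~\eqref{bianchi}, it follows that
\begin{equation}\label{firstvar}
\frac{d}{dt}\mathcal F(g,m)=-\int_M\langle S(g,m),\pa_tg-\Lie_Zg\rangle_g\,dm\qquad\text{if }\ \pa_tm=\Lie_Zm.
\end{equation}

The number $\lambda(g)=\min_m\mathcal F(g,m)$ is the lowest eigenvalue of $-4\Delta_g+R_g$. It is simple, and $e^{-f_g/2}$ is its normalized positive eigenfunction; equivalently, $R(g,m_g)\equiv\lambda(g)$. We write $S(g):=S(g,m_g)$ and we denote by $(\cdot,\cdot)_g$ the scalar product associated with~\eqref{norm}. Then~\eqref{bianchi} and~\eqref{firstvar0} yield
\begin{equation}\label{gradlambda}
\dv_{g,m_g}S(g)=0,\qquad D\lambda(g)v=-(S(g),v)_g.
\end{equation}
Finally, if $\rho\, m_g$ is a measure, expanding $|\nabla(f_g-\log\rho)|_g^2$ and integrating the mixed term by parts we get
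\begin{equation}\label{ground}
\mathcal F(g,\rho\, m_g)=\lambda(g)+\int_M\rho\,|\nabla\log\rho|_g^2\,dm_g.
\end{equation}

\section{Preliminary results}\label{sec:prelim}

The first lemma is the computation behind DeTurck's trick; see~\cite[Lemma 2.1]{Shi}.

\begin{lemma}\label{lem:shi}
Let $g,\bar g\in\Met$, and let $\nabla$, $\Rm$ and $\star$ refer to $\bar g$. Define the vector field $W=W(g,\bar g)$ by $W^k:=g^{ij}\big(\Gamma(g)_{ij}^k-\Gamma(\bar g)_{ij}^k\big)$. Then
\begin{equation}\label{shi}
-2\Ric_g+\Lie_Wg=g^{ab}\nabla_a\nabla_bg+g^{-1}\star g^{-1}\star\nabla g\star\nabla g+g^{-1}\star g\star\Rm.
\end{equation}
\end{lemma}

The next two lemmas are well known. We include the short arguments, since the exact number of derivatives matters later.

\begin{lemma}\label{lem:f}
Let $r>n/2+2$ be an integer. There is an open set $\mathcal U^r\subset H^r$ of metrics, containing $\Met$, such that $g\mapsto(\lambda(g),f_g)$ is a smooth map from $\mathcal U^r$ to $\R\times H^r$.
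\end{lemma}

\begin{proof}
Since $H^{r-2}$ is an algebra, the map
\[
(g,w,\ell)\mapsto\Big(-4\Delta_gw+R_gw-\ell w,\ \int_Mw^2\,dV_g-1\Big)\in H^{r-2}\times\R
\]
is smooth for metrics $g\in H^r$ and $(w,\ell)\in H^r\times\R$. It vanishes at $(g,e^{-f_g/2},\lambda(g))$ for $g\in\Met$. Its differential in $(w,\ell)$ is an isomorphism at this point, because the kernel of $-4\Delta_g+R_g-\lambda(g)$ is spanned by $e^{-f_g/2}$ and its range is the orthogonal complement of the kernel. The implicit function theorem gives, for nearby metrics, a normalized positive eigenfunction that depends smoothly on the metric. A positive eigenfunction belongs to the lowest eigenvalue.
\end{proof}

\begin{lemma}\label{lem:pull}
Let $s>n/2+2$ and $j\ge0$ be integers, and let $z$ be a smooth covariant $2$-tensor. There are $\delta,C>0$, depending only on $g_0,s,j$, such that the following holds.
\begin{itemize}
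\item[(i)] The map $X\mapsto\phi_X^*z$ is smooth from $H^s$ to $H^{s-1}$, and its differential at $0$ is $X\mapsto\Lie_Xz$. If $z$ and the metric defining $\phi_X$ depend smoothly on a real parameter, the map is jointly smooth.
\item[(ii)] If $\|X\|_{H^s},\|X'\|_{H^s}\le\delta$, then $\|\phi_X^*z-\phi_{X'}^*z\|_{H^{s-1}}\le C\|z\|_{H^s}\|X-X'\|_{H^s}$.
\item[(iii)] If $X$ is smooth and $\eta:=\|X\|_{C^{j+1}}\le\delta$, then
\[
\|(\phi_X^{-1})^*z\|_{C^j}\le(1+C\eta)\|z\|_{C^j},\qquad\|(\phi_X^{-1})^*z-z\|_{C^j}\le C\eta\|z\|_{C^{j+1}}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
In local coordinates $(\phi^*z)_{il}=(z_{ab}\circ\phi)\,\pa_i\phi^a\pa_l\phi^b$. Hence $\phi_X^*z(x)$ is a smooth function of $(x,X(x),\nabla X(x))$ and of the parameter, which gives (i).

For (ii) we differentiate this expression along $\phi=\phi_{X'+\sigma(X-X')}$, $\sigma\in[0,1]$. We obtain terms of the form $(\pa z\circ\phi)\,\dot\phi\,\pa\phi\,\pa\phi$ and $(z\circ\phi)\,\pa\dot\phi\,\pa\phi$, where $\|\dot\phi\|_{H^s}\le C\|X-X'\|_{H^s}$. Now $H^{s-1}$ is an algebra, and $\|w\circ\phi\|_{H^{s-1}}\le C\|w\|_{H^{s-1}}$ uniformly for $\phi$ in a small $H^s$ neighborhood of the identity, see~\cite[Section 2]{IKT}. Integrating in $\sigma$ we get (ii).

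The same computation in $C^j$ gives $\|\phi_X^*z-z\|_{C^j}\le C\eta\|z\|_{C^{j+1}}$. Taking $z=g_0$, we see that the $C^j$ norms defined by $g_0$ and by $\phi_X^*g_0$ differ by a factor at most $1+C\eta$. The norm of $z$ with respect to $\phi_X^*g_0$ equals $\|(\phi_X^{-1})^*z\|_{C^j}$, and the first inequality in (iii) follows. For the second one, write $(\phi_X^{-1})^*z-z=(\phi_X^{-1})^*(z-\phi_X^*z)$.
\end{proof}

\section{Setting of the problem}\label{sec:setting}

\subsection{The modified Ricci flow}
Let $\hat g(t)$, $t\in[0,T_{\max})$, be the maximal solution of~\eqref{RF} with $\hat g(0)=g_0$, see~\cite{Ham}. By Lemma~\ref{lem:f}, the function $f_{\hat g(t)}$ is smooth in space and time. Let $\chi_t$ be the flow of the vector field $-\nabla_{\hat g(t)}f_{\hat g(t)}$, with $\chi_0=\mathrm{id}$. Since $f_{\chi^*g}=f_g\circ\chi$ for every diffeomorphism $\chi$, the family
\begin{equation}\label{modflow}
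\gf(t):=\chi_t^*\hat g(t),\qquad t\in[0,T_{\max}),
\end{equation}
solves $\pa_t\gf=-2S(\gf)$, that is~\eqref{MAINEQ}, with $\gf(0)=g_0$.

\subsection{Minimizing movement scheme}
For $\tau>0$, $\eps\in(0,1)$ and $g,\gamma\in\Met$ we set
\[
\Phi_\tau(g,\gamma):=-2\lambda(g)+\frac1{2\tau}\|g-\gamma\|_\gamma^2,\qquad\Met_\eps(\gamma):=\Big\{g\in\Met:\max_M|g-\gamma|_\gamma\le\eps\Big\}.
\]

\begin{definition}[Constrained discrete flow]\label{def:flow}
A constrained discrete flow on $[0,T]$, with initial datum $g_0$, time step $\tau$ and constraint $\eps$, is a family $\{g_k\}_{0\le k\le T/\tau}\subset\Met$ such that $g_{k+1}$ minimizes $\Phi_\tau(\cdot,g_k)$ in $\Met_\eps(g_k)$ whenever $(k+1)\tau\le T$.
\end{definition}

To write the Euler--Lagrange equation we introduce the symmetric tensor
\begin{equation}\label{GA}
\mathcal G(g,\gamma)_{ij}:=\frac{dm_g}{dm_\gamma}\,\gamma_{ia}\,g^{ab}\,S(g)_{bc}\,g^{cd}\,\gamma_{dj},
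\end{equation}
which is characterized by
\begin{equation}\label{Gchar}
(\mathcal G(g,\gamma),v)_\gamma=(S(g),v)_g\qquad\text{for every symmetric $2$-tensor }v.
\end{equation}
By~\eqref{gradlambda}, $g$ is a critical point of $\Phi_\tau(\cdot,\gamma)$ if and only if
\begin{equation}\label{EL}
g-\gamma+2\tau\,\mathcal G(g,\gamma)=0.
\end{equation}

\begin{remark}\label{rem:constraint}
The constraint cannot be dropped in general. Suppose that $M$ carries a metric $g_+$ of positive scalar curvature. Then $\lambda(\sigma g_+)=\lambda(g_+)/\sigma\to+\infty$ as $\sigma\to0^+$, while $\|\sigma g_+-\gamma\|_\gamma$ stays bounded. Hence $\inf_{\Met}\Phi_\tau(\cdot,\gamma)=-\infty$ for all $\gamma$ and $\tau$. \fr
\end{remark}

\section{Semiconcavity of the entropy with respect to the \texorpdfstring{$L^2$}{L2} distance}\label{sec:semi}

In this section we prove~\eqref{semi-intro}. We fix $\bar g\in\Met$; norms, scalar products, covariant derivatives and curvatures without a subscript refer to $\bar g$. We set
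\[
\bar f:=f_{\bar g},\qquad\mu:=m_{\bar g},\qquad\bar S:=S(\bar g),\qquad V:=\nabla\bar f,
\]
and we let $K$ be a constant such that
\begin{equation}\label{K}
|\Rm|+|\nabla\Rm|+|\nabla\bar f|+|\nabla^2\bar f|+|\nabla^3\bar f|\le K\quad\text{on }M.
\end{equation}
The constants $C$ depend only on $n$ and $K$. We write $g=\bar g+h$, where $h$ is a smooth symmetric tensor with $|h|\le1/4$. The inverse $g^{ab}$ of $g$ then satisfies $\frac45\bar g^{ab}\le g^{ab}\le\frac43\bar g^{ab}$.

\subsection{A forced Ricci--DeTurck flow}
With $W=W(g,\bar g)$ as in Lemma~\ref{lem:shi}, we define
\begin{equation}\label{Qdef}
\mathcal Q(h):=-2\Ric_g+\Lie_{W-V}\,g+2\bar S.
\end{equation}
The drift and the forcing term are chosen so that $\mathcal Q(0)=0$. By~\eqref{shi},
\begin{equation}\label{Qexp}
\mathcal Q(h)=g^{ab}\nabla_a\nabla_bh-\nabla_Vh+g^{-1}\star g^{-1}\star\nabla h\star\nabla h+\Theta,
\end{equation}
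where $\Theta=g^{-1}\star g\star\Rm+g\star\nabla^2\bar f+2\bar S$. This tensor vanishes identically when $h=0$. Subtracting its value at $h=0$, we find
\begin{equation}\label{Theta}
|\Theta|\le C|h|,\qquad|\nabla\Theta|\le C(|h|+|\nabla h|).
\end{equation}
When $h$ depends on time we use the operator
\[
P:=\pa_t-g^{ab}\nabla_a\nabla_b+\nabla_V.
\]
The following lemma adapts to~\eqref{Qdef} the estimates of Shi~\cite{Shi} and Simon~\cite{Sim}. Its statement remains true if $\eps_n$ and $T_0$ are decreased.

\begin{lemma}\label{lem:flow}
There exist $\eps_n\in(0,1/8]$, depending only on $n$, and $C_0>0$, $T_0\in(0,1]$, depending only on $n$ and $K$ and satisfying $e^{C_0T_0}\le2$, with the following property. If $h_0$ is smooth and $|h_0|\le\eps_n$, then the problem
\begin{equation}\label{aux}
\pa_th=\mathcal Q(h),\qquad h(0)=h_0,
\end{equation}
has a smooth solution on $M\times[0,T_0]$, and there
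\begin{equation}\label{subsol}
|h|\le2\eps_n,\qquad P|h|^2\le-|\nabla h|^2+C_0|h|^2.
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{Qexp} the system is quasilinear and strictly parabolic, so it has a smooth solution for a short time.

\emph{Step 1: The bounds~\eqref{subsol}.} As long as $|h|\le2\eps_n$, formulas~\eqref{Qexp} and~\eqref{Theta} give
\[
P|h|^2=2\langle h,Ph\rangle-2g^{ab}\langle\nabla_ah,\nabla_bh\rangle\le\Big(c|h|-\frac85\Big)|\nabla h|^2+C_0|h|^2.
\]
For $\eps_n$ small this is the second inequality in~\eqref{subsol}. We choose $T_0\le1$ with $e^{C_0T_0}\le2$. The maximum principle yields $|h|^2\le2\eps_n^2$ for $t\le T_0$, so the value $2\eps_n$ is never reached. Hence~\eqref{subsol} holds at all times $t\le T_0$ at which the solution exists.

\emph{Step 2: The solution exists up to time $T_0$.} Differentiating~\eqref{aux} and commuting derivatives, we obtain
\[
|P\nabla h|\le c\big(|\nabla h||\nabla^2h|+|\nabla h|^3\big)+C(|h|+|\nabla h|).
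\]
By Young's inequality, $P|\nabla h|^2\le-|\nabla^2h|^2+c_1|\nabla h|^4+C$, with $c_1=c_1(n)$. Let $\beta:=1/(8c_1)$ and $\zeta:=(\beta+|h|^2)|\nabla h|^2$. We have
\[
2\big|g^{ab}\nabla_a|h|^2\,\nabla_b|\nabla h|^2\big|\le11|h||\nabla h|^2|\nabla^2h|\le\beta|\nabla^2h|^2+\frac{121|h|^2}{4\beta}|\nabla h|^4.
\]
If $121(2\eps_n)^2\le\beta$, the product rule and~\eqref{subsol} then give
\[
P\zeta\le\Big(2\beta c_1-1+\frac14\Big)|\nabla h|^4+C|\nabla h|^2+C=-\frac12|\nabla h|^4+C|\nabla h|^2+C\le C.
\]
Thus $\nabla h$ stays bounded for $t\le T_0$, by a constant that may depend on $h_0$. In local coordinates, each component of $h$ therefore solves a scalar uniformly parabolic equation with bounded right-hand side. The Krylov--Safonov estimate makes $h$, and hence $g^{ab}$, H\"older continuous up to the final time. The $L^p$ estimates do the same for $\nabla h$, and the Schauder estimates then bound all derivatives; see~\cite[Chapters IV and VII]{Lie}. So the solution can be continued up to $T_0$.
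\end{proof}

\subsection{The adjoint equation}
Let $m=\rho\mu$ be a measure, and define $f$ by $m=e^{-f}dV_g$. We associate with the pair $(h,\rho)$ the vector fields
\[
Z:=\nabla_gf+W-V,\qquad Y^k:=-\nabla_jg^{jk}+(g^{jk}-\bar g^{jk})\nabla_j\bar f.
\]
With $J:=dV_g/dV_{\bar g}$ we have $f=\bar f+\log J-\log\rho$ and $W^k=-J^{-1}\nabla_j(Jg^{jk})$. Therefore
\begin{equation}\label{Z}
Z^k=Y^k-g^{jk}\nabla_j\log\rho,\qquad|Y|\le c|\nabla h|+C|h|.
\end{equation}
Since $\Lie_{\nabla_gf}\,g=2\nabla_g^2f$, definition~\eqref{Qdef} can be rewritten as
\begin{equation}\label{key}
2\big(S(g,m)-\bar S\big)=\Lie_Zg-\mathcal Q(h).
\end{equation}
All the error terms will be estimated by means of $p:=|h|+|\nabla h|$, $q:=p+|\nabla\log\rho|$ and
\[
\mathcal I(h,\rho):=\int_M\Big((1+\rho)p^2+\rho\,|\nabla\log\rho|^2+(\sqrt\rho-1)^2\Big)\,d\mu.
\]
As $|\rho-1|\,p=|\sqrt\rho-1|(\sqrt\rho+1)p\le(\sqrt\rho-1)^2+\frac12(1+\rho)p^2$, we have
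\begin{equation}\label{Icontrols}
\int_M\big(\rho q^2+|\rho-1|\,p\big)\,d\mu\le3\,\mathcal I(h,\rho).
\end{equation}

Given the solution $h$ of~\eqref{aux}, we let $\rho$ solve the linear backward parabolic problem
\begin{equation}\label{adjoint}
\pa_t\rho=\dv_\mu\big(\rho Y-g^{-1}d\rho\big)\quad\text{on }M\times[0,T_0],\qquad\rho(T_0)=1.
\end{equation}
The solution is smooth and positive, and $\int_M\rho\,d\mu=1$ at all times. By~\eqref{Z}, the equation says that
\begin{equation}\label{transport}
\pa_tm=\Lie_Zm.
\end{equation}
No pointwise bound on $\rho$ is used in what follows.

\begin{lemma}\label{lem:I}
After decreasing $\eps_n=\eps_n(n)$ and $T_0=T_0(n,K)$, the solutions of~\eqref{aux} and~\eqref{adjoint} satisfy
\[
\int_0^{T_0}\mathcal I(h(t),\rho(t))\,dt\le C\|h_0\|_{\bar g}^2.
\]
\end{lemma}

\begin{proof}
For a function $u$ we have $\dv_\mu(g^{-1}du)=g^{ab}\nabla_a\nabla_bu-(Y+V)u$, and so $Pu=\pa_tu-\dv_\mu(g^{-1}du)-Yu$. Integrating by parts, we deduce
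\begin{equation}\label{duality}
\frac d{dt}\int_Mu\,d\mu=\int_M(Pu+Yu)\,d\mu,\qquad\frac d{dt}\int_Mu\rho\,d\mu=\int_M(Pu)\rho\,d\mu.
\end{equation}

\emph{Step 1: The unweighted energy.} By~\eqref{Z}, for $\eps_n$ small,
\[
\big|Y(|h|^2)\big|\le c|h||\nabla h|^2+C|h|^2|\nabla h|\le\frac12|\nabla h|^2+C|h|^2.
\]
The first identity in~\eqref{duality} with $u=|h|^2$, together with~\eqref{subsol} and Gr\"onwall's lemma, gives
\begin{equation}\label{unweighted}
\int_0^{T_0}\!\!\int_Mp^2\,d\mu\,dt\le C\|h_0\|_{\bar g}^2.
\end{equation}

\emph{Step 2: The weighted energy.} Set $A:=\int_M|h_0|^2\rho(0)\,d\mu$. The second identity in~\eqref{duality} and~\eqref{subsol} yield
\[
\frac d{dt}\Big(e^{-C_0t}\int_M|h|^2\rho\,d\mu\Big)\le-e^{-C_0t}\int_M|\nabla h|^2\rho\,d\mu.
\]
Since $e^{C_0T_0}\le2$, it follows that
\begin{equation}\label{weighted}
\max_{[0,T_0]}\int_M|h|^2\rho\,d\mu\le2A,\qquad\int_0^{T_0}\!\!\int_M|\nabla h|^2\rho\,d\mu\,dt\le2A.
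\end{equation}

\emph{Step 3: The Boltzmann entropy.} Let $H(t):=\int_M\rho\log\rho\,d\mu$, so that $H(T_0)=0$. From $\log\sqrt\rho\ge1-1/\sqrt\rho$ we get $\rho\log\rho-\rho+1\ge(\sqrt\rho-1)^2$, whence $H\ge\int_M(\sqrt\rho-1)^2\,d\mu$. By~\eqref{adjoint},
\[
H'=\int_M\rho\,\big(|d\log\rho|_g^2-Y(\log\rho)\big)\,d\mu\ge\int_M\rho\,\Big(\frac12|\nabla\log\rho|^2-|Y|^2\Big)\,d\mu.
\]
By~\eqref{Z} and~\eqref{weighted}, the integral of $\rho|Y|^2$ over $M\times[0,T_0]$ is at most $(c+CT_0)A$. We choose $T_0$ so that $CT_0\le1$. Then, for a constant $c_2=c_2(n)$ and all $t\in[0,T_0]$,
\begin{equation}\label{entropy}
\int_M\big(\sqrt{\rho(t)}-1\big)^2\,d\mu+\frac12\int_t^{T_0}\!\!\int_M\rho\,|\nabla\log\rho|^2\,d\mu\,dt'\le c_2A.
\end{equation}

\emph{Step 4: Estimate of $A$.} We use $\rho\le2+2(\sqrt\rho-1)^2$, the bound $|h_0|\le\eps_n$, and~\eqref{entropy} at $t=0$. This gives
\[
A\le2\|h_0\|_{\bar g}^2+2\eps_n^2c_2A.
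\]
If $4c_2\eps_n^2\le1$, we conclude that $A\le4\|h_0\|_{\bar g}^2$. The lemma now follows from~\eqref{unweighted}, \eqref{weighted} and~\eqref{entropy}.
\end{proof}

From now on $\eps_n$ and $T_0$ are fixed.

\subsection{The semiconcavity inequality}
We compare $\mathcal F$ with the first order expansion of $\lambda$ at $\bar g$ by setting
\[
\mathcal E(h,\rho):=\mathcal F(\bar g+h,\rho\mu)-\lambda(\bar g)+(\bar S,h)_{\bar g}.
\]

\begin{lemma}\label{lem:E}
Along the solutions of~\eqref{aux} and~\eqref{adjoint} we have
\[
\mathcal E(h,\rho)\le C\,\mathcal I(h,\rho),\qquad\frac d{dt}\mathcal E(h,\rho)\ge-C\,\mathcal I(h,\rho).
\]
\end{lemma}

\begin{proof}
Consider first any pair $(h,\rho)$ with $|h|\le1/4$, and a smooth symmetric contravariant $2$-tensor $\Xi$. We integrate by parts once in~\eqref{Qexp} and in $(\Lie_Zg)_{ij}=Z^k\nabla_kg_{ij}+g_{kj}\nabla_iZ^k+g_{ik}\nabla_jZ^k$. Since $|Z|\le Cq$ by~\eqref{Z}, we obtain
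\begin{align}
\Big|\int_M\Xi^{ij}\mathcal Q(h)_{ij}\,d\mu\Big|&\le C\int_M\big(|\nabla\Xi|+(1+p)|\Xi|\big)\,p\,d\mu,\label{testQ}\\
\Big|\int_M\Xi^{ij}(\Lie_Zg)_{ij}\,d\mu\Big|&\le C\int_M\big(|\nabla\Xi|+(1+p)|\Xi|\big)\,q\,d\mu.\label{testZ}
\end{align}

\emph{Estimate of $\mathcal E$.} Fix a time and set $g_\sigma:=\bar g+\sigma h$ for $\sigma\in[0,1]$. We apply~\eqref{firstvar0} along $g_\sigma$, keeping $m=\rho\mu$ fixed, and we use~\eqref{ground}. This gives
\begin{equation}\label{Eexp}
\begin{split}
\mathcal E(h,\rho)={}&\int_M\rho\,|\nabla\log\rho|^2\,d\mu+\int_0^1\!\!\int_M\big(\langle\bar S,h\rangle-\rho\langle\bar S,h\rangle_{g_\sigma}\big)\,d\mu\,d\sigma\\
&-\int_0^1\!\!\int_M\rho\,\langle S(g_\sigma,m)-\bar S,h\rangle_{g_\sigma}\,d\mu\,d\sigma.
\end{split}
\end{equation}
The second integrand is bounded by $C(|\rho-1||h|+\rho|h|^2)$. For the third one we apply~\eqref{key}, \eqref{testQ} and~\eqref{testZ} to the pair $(\sigma h,\rho)$, with $\Xi^{ij}:=\rho\,g_\sigma^{ia}g_\sigma^{jb}h_{ab}$. Here $|\nabla\Xi|\le C\rho q$ and $(1+p)|\Xi|\le C\rho(1+p)|h|\le C\rho p$. Hence the last term in~\eqref{Eexp} is at most $C\int_M\rho q^2\,d\mu$, and~\eqref{Icontrols} gives the first inequality.

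\emph{Estimate of $\frac d{dt}\mathcal E$.} Write $S=S(g,m)$. By~\eqref{aux} and~\eqref{key} we have $\pa_tg-\Lie_Zg=-2(S-\bar S)$. In view of~\eqref{transport}, formula~\eqref{firstvar} applies and yields
\[
\frac d{dt}\mathcal F(g,m)=2\int_M\langle S,S-\bar S\rangle_g\,dm=2\int_M|S-\bar S|_g^2\,dm+\int_M\langle\bar S,\Lie_Zg-\mathcal Q(h)\rangle_g\,dm.
\]
We discard the square, add $\frac d{dt}(\bar S,h)_{\bar g}=(\bar S,\mathcal Q(h))_{\bar g}$, and use~\eqref{ibp}. We arrive at
\begin{equation}\label{Eder}
\frac d{dt}\mathcal E(h,\rho)\ge-2\int_M(\dv_{g,m}\bar S)(Z)\,\rho\,d\mu+\int_M\Xi^{ij}\mathcal Q(h)_{ij}\,d\mu,
\end{equation}
where now $\Xi^{ij}:=(\bar g^{ia}\bar g^{jb}-\rho\,g^{ia}g^{jb})\bar S_{ab}$.

By~\eqref{gradlambda}, $\dv_{\bar g,\mu}\bar S=0$. Moreover, the connections of $g$ and $\bar g$ differ by $g^{-1}\star\nabla h$, and $|df-d\bar f|\le c|\nabla h|+|\nabla\log\rho|$. Hence $|\dv_{g,m}\bar S|\le Cq$, and the first integral in~\eqref{Eder} is bounded in absolute value by $C\int_M\rho q^2\,d\mu$. Next,
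\[
|\Xi|\le C\big(|\rho-1|+\rho|h|\big),\qquad|\nabla\Xi|\le C\big(|\rho-1|+\rho q\big).
\]
By~\eqref{testQ}, the second integral in~\eqref{Eder} is bounded in absolute value by
\[
C\int_M\big(|\rho-1|\,p+\rho q^2+(1+\rho)p^2\big)\,d\mu.
\]
Another application of~\eqref{Icontrols} completes the proof.
\end{proof}

\begin{theorem}\label{thm:semi}
There exists $\eps_n>0$, depending only on $n$, with the following property. Let $\bar g\in\Met$ satisfy~\eqref{K}. Then, for a constant $C=C(n,K)$ and every $g\in\Met_{\eps_n}(\bar g)$,
\begin{equation}\label{semi}
\lambda(g)\le\lambda(\bar g)-\big(S(\bar g),g-\bar g\big)_{\bar g}+C\|g-\bar g\|_{\bar g}^2.
\end{equation}
\end{theorem}

\begin{proof}
Let $h$ and $\rho$ solve~\eqref{aux} and~\eqref{adjoint} with $h_0:=g-\bar g$, and write $\mathcal E(t)$, $\mathcal I(t)$ for the two functionals at time $t$. By Lemma~\ref{lem:E}, for every $t\in[0,T_0]$,
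\[
\mathcal E(0)=\mathcal E(t)-\int_0^t\mathcal E'(t')\,dt'\le C\,\mathcal I(t)+C\int_0^{T_0}\mathcal I(t')\,dt'.
\]
Averaging over $t$ and using Lemma~\ref{lem:I}, we get $\mathcal E(0)\le C\|h_0\|_{\bar g}^2$. Since $\lambda(g)\le\mathcal F(g,\rho(0)\mu)$, this proves~\eqref{semi}.
\end{proof}

\section{Estimates for a single step}\label{sec:step}

In this section and in the next one we solve~\eqref{EL} in two cases at once:
\begin{itemize}
\item[(A)] $\mathcal G$ is given by~\eqref{GA};
\item[(B)] $\mathcal G(g,\gamma):=\Ric_g-\kappa g$ for a fixed $\kappa\in\R$, so that~\eqref{EL} is a step of~\eqref{RI}.
\end{itemize}
In both cases
\begin{equation}\label{natural}
\mathcal G(\phi^*g,\phi^*\gamma)=\phi^*\mathcal G(g,\gamma)\qquad\text{for every smooth diffeomorphism }\phi.
\end{equation}
We let $\gf(t)$, $t\in[0,T]$, be a smooth solution of
\begin{equation}\label{genflow}
\pa_t\gf=-2\,\mathcal G(\gf,\gf),\qquad\gf(0)=g_0.
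\end{equation}
In case (A) this is~\eqref{MAINEQ}. We fix an even integer $s>n/2+3$. The constants $C$ may depend on $\gf|_{[0,T]}$, $s$ and $\kappa$, but not on $\tau$ or $t$.

By Lemma~\ref{lem:f}, the map
\begin{equation}\label{Gsmooth}
\mathcal G:\mathcal U^{s+1}\times\mathcal U^{s-1}\to H^{s-1}
\end{equation}
is smooth. The set $\{(\gf(t),\gf(t)):t\in[0,T]\}$ is compact. Hence it has a neighborhood of fixed radius in $H^{s+1}\times H^{s-1}$ on which $\mathcal G$ is defined and has bounded first and second differentials.

\subsection{The linearized operator}
Let $D_1\mathcal G$ be the differential of $\mathcal G$ in its first argument, and let $f'_gu$ be the differential of $g\mapsto f_g$ in the direction $u$. In case (A) we define the vector field
\[
\mathcal A_gu:=\Big(\dv_gu-\frac12\,d\tr_gu+d(f'_gu)\Big)^{\sharp},
\]
where the index is raised with $g$. In case (B) we omit the last term. By Lemma~\ref{lem:f}, the map $(g,u)\mapsto\mathcal A_gu$ is smooth from $\mathcal U^{s+1}\times H^{s+1}$ to $H^s$.

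\begin{lemma}\label{lem:lin}
Let $b=\gf(t)$ for some $t\in[0,T]$. For every symmetric tensor $u\in H^{s+1}$,
\begin{equation}\label{lin}
2D_1\mathcal G(b,b)u=-\Delta_bu+\Lie_{\mathcal A_bu}\,b+\mathcal B_bu,
\end{equation}
where $\mathcal B_b$ is linear and
\begin{equation}\label{ABbounds}
\|\mathcal A_bu\|_{H^{s}}\le C\|u\|_{H^{s+1}},\qquad\|\mathcal A_bu\|_{H^{s-1}}+\|\mathcal B_bu\|_{H^{s-1}}\le C\|u\|_{H^s}.
\end{equation}
\end{lemma}

\begin{proof}
In this proof all operations refer to $b$. The variation formulas for the Ricci tensor (see~\cite[Proposition 2.3.7]{Top}) and for the Christoffel symbols give
\begin{align*}
2\frac d{d\sigma}\Big|_{\sigma=0}\Ric_{b+\sigma u}&=-\Delta u+\Lie_{(\dv u-\frac12d\tr u)^\sharp}\,b+\Rm\star u,\\
2\frac d{d\sigma}\Big|_{\sigma=0}\nabla^2_{b+\sigma u}f_{b+\sigma u}&=\Lie_{\nabla(f'_bu)}\,b+\nabla u\star\nabla f_b.
\end{align*}
In case (A), the remaining factors in~\eqref{GA} contribute $(\tr u-2f'_bu)S(b)+u\star S(b)$ to the left-hand side of~\eqref{lin}. In case (B), the remaining term is $-2\kappa u$. This proves~\eqref{lin}. The bounds follow from $\|f'_bu\|_{H^r}\le C\|u\|_{H^r}$ for $r\in\{s,s+1\}$, which is a consequence of Lemma~\ref{lem:f}.
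\end{proof}

\subsection{Solvability up to a diffeomorphism}
For symmetric $2$-tensors we use the norms
\[
\|u\|_{r,t}:=\big\|(1-\Delta_{\gf(t)})^{r/2}u\big\|_{L^2(\gf(t))},\qquad r\in\{s-1,s,s+1\},
\]
where $L^2(\gf(t))$ refers to the metric $\gf(t)$ and to its Riemannian volume. They are equivalent to the $H^r$ norms, uniformly in $t$. Since $s$ is even, $(1-\Delta_{\gf(t)})^{s/2}$ is a differential operator with coefficients smooth in $t$, and thus
\begin{equation}\label{normchange}
\|u\|_{s,t+\tau}^2\le(1+C\tau)\|u\|_{s,t}^2.
\end{equation}
The Lie derivative in~\eqref{lin} is of second order in $u$ and destroys ellipticity. We cancel it by moving the datum $\gamma$ with a diffeomorphism that depends on the unknown.

\begin{proposition}\label{prop:step}
There exist $\tau_*,C_*>0$ with the following property. Let $0<\tau\le\tau_*$ and $0\le t\le T-\tau$, and let $e$ be a smooth symmetric tensor with $\|e\|_{s,t}\le\tau^{3/4}$. Then there are a smooth symmetric tensor $u$ and a smooth vector field $X$ such that $\phi_X$ is a diffeomorphism, the tensors
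\[
g:=\gf(t+\tau)+u,\qquad\gamma:=\phi_X^*\big(\gf(t)+e\big)
\]
are metrics satisfying~\eqref{EL}, and
\begin{equation}\label{stepest}
\|u\|_{s,t+\tau}^2\le(1+C_*\tau)\|e\|_{s,t}^2+C_*\tau^3,\qquad\|X\|_{H^{s-1}}\le C_*\tau\|u\|_{s,t+\tau}.
\end{equation}
\end{proposition}

\begin{proof}
We write $a:=\gf(t)$, $b:=\gf(t+\tau)$, $\Delta:=\Delta_b$ and $\|\cdot\|_r:=\|\cdot\|_{r,t+\tau}$. We assume throughout that $\tau$ is small. The tensor $z:=a+e-b$ satisfies
\begin{equation}\label{zbound}
\|z\|_s\le\|e\|_s+C\tau\le C\tau^{3/4}.
\end{equation}
We look for $u$ in the ball
\[
\mathfrak B:=\big\{u\in H^{s+1}:\tn u\le\tau^{2/3}\big\},\qquad\tn u^2:=\|u\|_s^2+\tau\|u\|_{s+1}^2.
\]
For $u\in\mathfrak B$ we set
\[
X(u):=\tau\mathcal A_bu,\qquad\gamma(u):=\phi_{X(u)}^*(a+e),\qquad\mathcal H(u):=b+u-\gamma(u)+2\tau\,\mathcal G\big(b+u,\gamma(u)\big).
\]
Note that $\|u\|_{s+1}\le\tau^{1/6}$ and $\|X(u)\|_{H^s}\le C\tau^{7/6}$. In particular $b+u$ and $a+e$ are metrics, and $\phi_{X(u)}$ is a diffeomorphism. We have to solve $\mathcal H(u)=0$.

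\emph{Step 1: Reduction to an elliptic equation.} We introduce the error terms
\begin{align*}
N(u)&:=\gamma(u)-b-z-\Lie_{X(u)}b,\\
U(u)&:=2\big[\mathcal G(b+u,\gamma(u))-\mathcal G(b,b)-D_1\mathcal G(b,b)u\big],\\
\omega&:=\frac{b-a}\tau+2\,\mathcal G(b,b).
\end{align*}
When we insert~\eqref{lin} in the definition of $\mathcal H$, the two Lie derivatives cancel and we find
\begin{equation}\label{reduced}
\mathcal H(u)=u-\tau\Delta u-e-\tau\mathcal R(u),\qquad\mathcal R(u):=\frac{N(u)}\tau-U(u)-\mathcal B_bu-\omega.
\end{equation}
We claim that, for all $u,u'\in\mathfrak B$,
\begin{align}
\|\mathcal R(0)\|_{s-1}&\le C(\tau+\|e\|_s),\label{R0}\\
\|\mathcal R(u)-\mathcal R(u')\|_{s-1}&\le C\|u-u'\|_s+C\tau^{1/6}\|u-u'\|_{s+1}.\label{RLip}
\end{align}

\emph{Estimate of $N$.} Let $X=X(u)$ and $X'=X(u')$. We have $N(0)=0$ and
\[
N(u)=\big(\phi_X^*b-b-\Lie_Xb\big)+\big(\phi_X^*z-z\big).
\]
To the first bracket we apply Lemma~\ref{lem:pull}(i), with time as the parameter, and to the second one Lemma~\ref{lem:pull}(ii). Using~\eqref{ABbounds} and~\eqref{zbound} we obtain
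\[
\|N(u)-N(u')\|_{s-1}\le C\big(\|X\|_{H^s}+\|X'\|_{H^s}+\|z\|_s\big)\|X-X'\|_{H^s}\le C\tau^{7/4}\|u-u'\|_{s+1}.
\]
As a consequence,
\begin{equation}\label{gammaest}
\|\gamma(u)-\gamma(u')\|_{s-1}\le C\tau\|u-u'\|_{s+1},\qquad\|\gamma(u)-b\|_{s-1}\le C\tau^{3/4}.
\end{equation}

\emph{Estimate of $U$.} By~\eqref{gammaest}, the pairs $(b+u,\gamma(u))$ lie in a ball of radius $C\tau^{1/6}$ around $(b,b)$ in $H^{s+1}\times H^{s-1}$. On this ball the map~\eqref{Gsmooth} is defined, $D_1\mathcal G$ differs from $D_1\mathcal G(b,b)$ by at most $C\tau^{1/6}$, and the differential in the second argument is bounded. Therefore
\[
\|U(u)-U(u')\|_{s-1}\le C\tau^{1/6}\|u-u'\|_{s+1}+C\|\gamma(u)-\gamma(u')\|_{s-1}\le C\tau^{1/6}\|u-u'\|_{s+1}.
\]
Since $\gamma(0)=b+z$, we also have $\|U(0)\|_{s-1}\le C\|z\|_{s-1}\le C(\tau+\|e\|_s)$.

Finally, $\|\omega\|_{s-1}\le C\tau$ by~\eqref{genflow} and Taylor's formula, while $\mathcal B_b$ is controlled by~\eqref{ABbounds}. This proves~\eqref{R0} and~\eqref{RLip}.

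\emph{Step 2: Existence.} Given $w_0\in H^s$ and $w_1\in H^{s-1}$, the equation $v-\tau\Delta v=w_0+\tau w_1$ has a unique solution $v\in H^{s+1}$. Writing $1-\tau\Delta=(1-\tau)+\tau(1-\Delta)$ and pairing with $(1-\Delta)^sv$, we get
\begin{equation}\label{resolvent}
(1-\tau)\|v\|_s^2+\tau\|v\|_{s+1}^2\le\|w_0\|_s\|v\|_s+\tau\|w_1\|_{s-1}\|v\|_{s+1}.
\end{equation}
In particular, $\tn v\le2(\|w_0\|_s+\tau^{1/2}\|w_1\|_{s-1})$. By~\eqref{R0} and~\eqref{RLip}, the map $\mathcal T(u):=(1-\tau\Delta)^{-1}(e+\tau\mathcal R(u))$ then satisfies
\[
\tn{\mathcal T(0)}\le C\tau^{3/4}\le\frac14\tau^{2/3},\qquad\tn{\mathcal T(u)-\mathcal T(u')}\le C\tau^{1/6}\tn{u-u'}\le\frac14\tn{u-u'}.
\]
Hence $\mathcal T$ has a fixed point $u$ in the interior of $\mathfrak B$, and $\mathcal H(u)=0$. Moreover,
\begin{equation}\label{iso}
D\mathcal H(u)=(1-\tau\Delta)\big(1-D\mathcal T(u)\big):H^{s+1}\to H^{s-1}\quad\text{is an isomorphism}.
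\end{equation}

\emph{Step 3: Proof of~\eqref{stepest}.} We apply~\eqref{resolvent} with $v=u$, $w_0=e$ and $w_1=\mathcal R(u)$. By~\eqref{R0} and~\eqref{RLip},
\[
(1-\tau)\|u\|_s^2+\tau\|u\|_{s+1}^2\le\frac12\|e\|_s^2+\frac12\|u\|_s^2+C\tau\big(\tau+\|e\|_s+\|u\|_s\big)\|u\|_{s+1}+C\tau^{7/6}\|u\|_{s+1}^2.
\]
Young's inequality allows us to absorb the terms containing $\|u\|_{s+1}$, and we are left with
\[
(1-C\tau)\|u\|_s^2\le(1+C\tau)\|e\|_s^2+C\tau^3.
\]
Together with~\eqref{normchange}, this is the first inequality in~\eqref{stepest}. The second one, for $X:=X(u)$, follows from~\eqref{ABbounds}.

\emph{Step 4: Smoothness.} We use invariance under diffeomorphisms, in the manner of~\cite{EM,Ang}. Let $\xi$ be a smooth vector field and $\theta_\sigma$ its flow. Define $\mathcal H_\sigma$ in the same way as $\mathcal H$, after replacing $a$, $b$, $e$, and the metric $g_0$ in the definition of $\phi_X$, by their pull-backs under $\theta_\sigma$. All these tensors are smooth. Hence, by Lemma~\ref{lem:pull}(i) and the smoothness of $\mathcal A$ and $\mathcal G$, the map $(\sigma,v)\mapsto\mathcal H_\sigma(v)$ is smooth from a neighborhood of $(0,u)$ in $\R\times H^{s+1}$ to $H^{s-1}$. By~\eqref{iso} and the implicit function theorem, its zeros near $(0,u)$ form a smooth curve $\sigma\mapsto v_\sigma\in H^{s+1}$.

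On the other hand, every operation in the definition of $\mathcal H$ commutes with pull-backs, so that $\mathcal H_\sigma(\theta_\sigma^*u)=\theta_\sigma^*\mathcal H(u)=0$. As $\sigma\mapsto\theta_\sigma^*u$ is continuous in $H^{s+1}$, we have $v_\sigma=\theta_\sigma^*u$ for small $\sigma$. Differentiating at $\sigma=0$, we find that the distribution $\Lie_\xi^lu$ belongs to $H^{s+1}$ for every $l$. We now choose $\xi$ equal to a coordinate vector field near a given point. Then $\sum_i\pa_i^{2l}u$ is in $L^2$ near that point, and elliptic regularity gives $u\in H^{2l}$ for every $l$. Thus $u$ is smooth, and so is $X=\tau\mathcal A_bu$ by Lemma~\ref{lem:f}.
\end{proof}

\section{Iteration}\label{sec:iter}

We keep the setting of Section~\ref{sec:step}. When Proposition~\ref{prop:step} is iterated, each diffeomorphism turns out to be $O(\tau^2)$ close to the identity. All of them can therefore be undone at a total cost $O(\tau)$.

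\begin{proposition}[Iteration]\label{prop:iter}
In both cases {\rm(A)} and {\rm(B)}, for every $j\in\N$ there exist $\tau_j,C_j>0$ with the following property. For $0<\tau\le\tau_j$ there is a family $\{g_k\}_{0\le k\le T/\tau}\subset\Met$, starting from $g_0$, such that
\begin{equation}\label{ELk}
g_{k+1}-g_k+2\tau\,\mathcal G(g_{k+1},g_k)=0\qquad\text{whenever }(k+1)\tau\le T,
\end{equation}
and
\begin{equation}\label{error}
\max_{k\tau\le T}\|g_k-\gf(k\tau)\|_{C^j}\le C_j\tau.
\end{equation}
\end{proposition}

\begin{proof}
We choose an even integer $s>n/2+j+3$, so that $H^{s-1}\subset C^{j+1}$.

\emph{Step 1: The sequence in a moving gauge.} Set $e_0:=0$. If $(k+1)\tau\le T$ and $\|e_k\|_{s,k\tau}\le\tau^{3/4}$, we let $e_{k+1}$ and $X_{k+1}$ be the tensor and the vector field given by Proposition~\ref{prop:step} for $t=k\tau$ and $e=e_k$. By~\eqref{stepest} and induction,
\[
\|e_k\|_{s,k\tau}^2\le\big((1+C_*\tau)^k-1\big)\tau^2\le\exp(C_*T)\,\tau^2.
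\]
For small $\tau$ the right-hand side is less than $\tau^{3/2}$, so the construction continues as long as $k\tau\le T$. Moreover,
\begin{equation}\label{eX}
\|e_k\|_{C^{j+1}}\le C\tau,\qquad\|X_k\|_{C^{j+1}}\le C\tau^2.
\end{equation}
Set $\tilde g_k:=\gf(k\tau)+e_k$ and $\phi_k:=\phi_{X_k}$. By construction, the pair $(\tilde g_{k+1},\phi_{k+1}^*\tilde g_k)$ satisfies~\eqref{EL}.

\emph{Step 2: Removing the gauge.} Let $\Psi_0:=\mathrm{id}$, $\Psi_k:=\phi_1\circ\dots\circ\phi_k$, and $g_k:=(\Psi_k^{-1})^*\tilde g_k$. Then $\Psi_{k+1}^*g_{k+1}=\tilde g_{k+1}$ and $\Psi_{k+1}^*g_k=\phi_{k+1}^*\tilde g_k$. Hence~\eqref{ELk} follows from~\eqref{natural}.

Writing $L_i:=(\phi_i^{-1})^*$, we have $(\Psi_k^{-1})^*=L_1\cdots L_k$, and therefore
\[
g_k-\tilde g_k=\sum_{i=1}^kL_1\cdots L_{i-1}\big(L_i\tilde g_k-\tilde g_k\big).
\]
Lemma~\ref{lem:pull}(iii) and~\eqref{eX} give
\[
\|g_k-\tilde g_k\|_{C^j}\le k\,(1+C\tau^2)^k\,C\tau^2\,\|\tilde g_k\|_{C^{j+1}}\le C\tau.
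\]
Combined with the bound on $e_k$, this proves~\eqref{error}.
\end{proof}

The family constructed here could in principle depend on $j$. The uniqueness statements of the next two sections show that, for small $\tau$, it does not.

\section{Proof of the main theorem}\label{sec:main}

It remains to show that the critical points found in Proposition~\ref{prop:iter} are the minimizers required by Definition~\ref{def:flow}. This is where Theorem~\ref{thm:semi} enters.

\begin{theorem}\label{thm:main}
Let $(M,g_0)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, and let $\gf(t)$, $t\in[0,T_{\max})$, be the modified Ricci flow~\eqref{modflow}. Let $0<\eps\le\eps_n/2$, where $\eps_n$ is the dimensional constant of Theorem~\ref{thm:semi}, and let $0<T<T_{\max}$. Then there exists $\bar\tau>0$ such that the following holds.
\begin{itemize}
\item[(i)] For every $\tau\in(0,\bar\tau]$ there is exactly one constrained discrete flow $\{g_k\}$ on $[0,T]$ with initial datum $g_0$, time step $\tau$ and constraint $\eps$. It satisfies $\max_M|g_{k+1}-g_k|_{g_k}<\eps$ and the Euler--Lagrange equation~\eqref{ELk}, with $\mathcal G$ as in~\eqref{GA}.
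\item[(ii)] For such $\tau$, for $(k+1)\tau\le T$ and for every $g\in\Met_\eps(g_k)$,
\begin{equation}\label{growth}
\Phi_\tau(g,g_k)\ge\Phi_\tau(g_{k+1},g_k)+\frac1{4\tau}\|g-g_{k+1}\|_{g_k}^2.
\end{equation}
In particular, every minimizing sequence converges to $g_{k+1}$ in $L^2$.
\item[(iii)] For every $j\in\N$ there is a constant $C_j$ such that, for all sufficiently small $\tau$,
\[
\max_{k\tau\le T}\|g_k-\gf(k\tau)\|_{C^j}\le C_j\tau.
\]
\end{itemize}
\end{theorem}

\begin{proof}
Fix an integer $j>n/2+3$, and let $\{g_k\}$ be the family given by Proposition~\ref{prop:iter} in case (A). The constants below are independent of $k$ and $\tau$.

\emph{Claim: For small $\tau$, this family satisfies~\eqref{growth}.}

By~\eqref{error}, each $g_k$ lies within $C\tau$, in $H^j$, of the compact set $\gf([0,T])$. By Lemma~\ref{lem:f}, the functions $f_{g_k}$ are then bounded in $H^j\subset C^3$. Hence all the metrics $g_k$ satisfy~\eqref{K} with the same $K$, and the norms $\|\cdot\|_{g_k}$ are uniformly equivalent. Moreover,~\eqref{error} gives
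\begin{equation}\label{inactive}
\max_M|g_{k+1}-g_k|_{g_k}\le C\tau<\eps.
\end{equation}

Let $g\in\Met_\eps(g_k)$ and $v:=g-g_{k+1}$. By~\eqref{inactive},
\[
|v|_{g_{k+1}}\le(1+C\tau)(\eps+C\tau)\le\eps_n.
\]
We can thus apply Theorem~\ref{thm:semi} with $\bar g=g_{k+1}$, and we obtain
\[
-2\lambda(g)+2\lambda(g_{k+1})\ge2\big(S(g_{k+1}),v\big)_{g_{k+1}}-C\|v\|_{g_k}^2.
\]
On the other hand,~\eqref{ELk} and~\eqref{Gchar} yield
\begin{align*}
\frac1{2\tau}\Big(\|g-g_k\|_{g_k}^2-\|g_{k+1}-g_k\|_{g_k}^2\Big)&=\frac1\tau(g_{k+1}-g_k,v)_{g_k}+\frac1{2\tau}\|v\|_{g_k}^2\\
&=-2\big(S(g_{k+1}),v\big)_{g_{k+1}}+\frac1{2\tau}\|v\|_{g_k}^2.
\end{align*}
When we add the last two formulas the linear terms cancel, and
\[
\Phi_\tau(g,g_k)-\Phi_\tau(g_{k+1},g_k)\ge\Big(\frac1{2\tau}-C\Big)\|v\|_{g_k}^2.
\]
The claim follows as soon as $4C\tau\le1$.

By~\eqref{inactive} and~\eqref{growth}, the metric $g_{k+1}$ belongs to $\Met_\eps(g_k)$ and is the only minimizer of $\Phi_\tau(\cdot,g_k)$ there. By induction on $k$, the family $\{g_k\}$ is the only constrained discrete flow starting from $g_0$. Using one value of $j$, we obtain $\bar\tau$ and statements (i) and (ii). For any larger $j$, the same argument shows that the family of Proposition~\ref{prop:iter} coincides with this unique flow when $\tau$ is small. Thus (iii) follows from~\eqref{error}.
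\end{proof}

\begin{remark}
The rate in (iii) cannot be improved. Let $g_0$ be the round metric of the unit sphere $\mathbb S^n$, so that $\gf(t)=(1-2(n-1)t)g_0$. By uniqueness, each $g_k$ is invariant under $O(n+1)$, that is, $g_k=\alpha_kg_0$ with $\alpha_k>0$. Equation~\eqref{ELk} becomes
\[
\alpha_{k+1}=\alpha_k-2(n-1)\tau\,(\alpha_k/\alpha_{k+1})^2.
\]
Hence $\alpha_{k+1}<\alpha_k\le1$ and $\alpha_k-\alpha_{k+1}\ge2(n-1)\tau$, which gives $(\alpha_k/\alpha_{k+1})^2\ge1+4(n-1)\tau$. Summing over the steps, at time $t=k\tau$ we find
\[
\big(1-2(n-1)t\big)-\alpha_k\ge8(n-1)^2\,t\,\tau.
\]
So the error is of exact order $\tau$. \fr
\end{remark}

\section{Consistency of the Ricci iteration}\label{sec:RI}

We conclude with the iteration~\eqref{RI}. Existence and convergence are contained in Proposition~\ref{prop:iter}. Uniqueness comes from the Bianchi identity, which forces every solution to be in DeTurck's gauge with respect to the previous metric. This is a classical observation in the study of the prescribed Ricci curvature equation, see~\cite{DK}.

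\begin{theorem}\label{thm:RI}
There exists $\eps_n'>0$, depending only on $n$, with the following property. Let $(M,g_0)$ be a closed connected smooth Riemannian manifold of dimension $n\ge2$, let $\kappa\in\R$, and let $\gf(t)$, $t\in[0,T]$, be a smooth solution of
\[
\pa_t\gf=-2(\Ric_{\gf}-\kappa\,\gf),\qquad\gf(0)=g_0.
\]
For all sufficiently small $\tau$ there is exactly one family $\{g_k\}_{0\le k\le T/\tau}\subset\Met$ that starts from $g_0$, solves~\eqref{RI}, and satisfies $g_{k+1}\in\Met_{\eps_n'}(g_k)$. Moreover, for every $j\in\N$,
\[
\max_{k\tau\le T}\|g_k-\gf(k\tau)\|_{C^j}=O(\tau)\qquad\text{as }\tau\to0.
\]
\end{theorem}

\begin{proof}
Fix $j\ge2$, and let $\{g_k\}$ be the family given by Proposition~\ref{prop:iter} in case (B). For small $\tau$ it satisfies $g_{k+1}\in\Met_{\eps_n'}(g_k)$. As in the proof of Theorem~\ref{thm:main}, it is enough to show that $g_{k+1}$ is the only solution $g\in\Met_{\eps_n'}(\gamma)$ of
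\begin{equation}\label{RIstep}
(1-2\tau\kappa)\,g+2\tau\Ric_g=\gamma,\qquad\gamma:=g_k.
\end{equation}
We take $\eps_n'\le1/4$. In the rest of the proof $\nabla$, $\Rm$, $\star$ and the norms refer to $\gamma$, and $C$ is independent of $k$, $\tau$ and $g$.

Let $g$ be such a solution. The operator $\dv_g-\frac12d\tr_g$ annihilates both $g$ and $\Ric_g$, and hence also $\gamma$. Therefore
\[
W(g,\gamma)^i=-\gamma^{il}\Big(\dv_g\gamma-\frac12\,d\tr_g\gamma\Big)_l=0.
\]
By Lemma~\ref{lem:shi}, equation~\eqref{RIstep} then implies
\[
(1-2\tau\kappa)\,g-\gamma=\tau\big(g^{ab}\nabla_a\nabla_bg+g^{-1}\star g^{-1}\star\nabla g\star\nabla g+g^{-1}\star g\star\Rm\big).
\]
The same equation holds for $g_{k+1}$, and $|\nabla g_{k+1}|+|\nabla^2g_{k+1}|+|\Rm|\le C$ by~\eqref{error}. Subtracting the two equations, we see that $v:=g-g_{k+1}$ satisfies $|v|\le2\eps_n'$ and
\[
\big|v-\tau g^{ab}\nabla_a\nabla_bv\big|\le\tau\big(c|\nabla v|^2+C|\nabla v|+C|v|\big).
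\]
At a maximum point of $|v|^2$ we have $\langle v,g^{ab}\nabla_a\nabla_bv\rangle\le-\frac45|\nabla v|^2$. If $2c\,\eps_n'\le2/5$, at this point we obtain
\[
|v|^2\le\tau\Big(-\frac25|\nabla v|^2+C|v||\nabla v|+C|v|^2\Big)\le C\tau|v|^2.
\]
For $C\tau<1$ this forces $v\equiv0$.
\end{proof}

\end{document}
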